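\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Ea}{\mathcal{E}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{A splitting theorem for mean field interacting diffusions\\ at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $N$ diffusions on a compact manifold, or in a Gaussian well, with a smooth bounded mean field interaction of gradient type. We prove that their equilibrium measure, once a fixed number of Gaussian coordinates is added, is the image of a product measure under a diffeomorphism that is bi-Lipschitz uniformly in $N$. The product consists of $N$ independent particles and one finite dimensional Gibbs measure at temperature $1/N$. The potential of this last factor has the same critical points, values and indices as the free energy. No convexity, smallness or nondegeneracy is assumed, and the distortion stays bounded through phase transitions. As a consequence, the logarithmic Sobolev constant and all the slow eigenvalues of the particle system are comparable to those of a finite dimensional diffusion. We determine the order of the whole slow spectrum at a critical point and under continuous symmetry breaking. The proof applies the first variational equation to an auxiliary deterministic particle flow.
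\end{abstract}

\section{Introduction}

\subsection{Description of the models}

Products of Riemannian manifolds carry the product metric, and $\Vert\cdot\Vert$ is the operator norm on linear maps. The letters $c,C$ stand for positive constants that do not depend on the number $N$ of particles. We write $a\asymp b$ when $ca\le b\le Ca$, and $\gamma_k$ is the standard Gaussian measure on $\RR^k$.

Let $(T_s)_{s\in[0,1]}$ be the flow of a vector field $X_s$ that depends on a parameter $a$. The first variational equation and Gronwall's lemma give
\begin{equation}\label{var}
\Vert DT_s\Vert\vee\Vert DT_s^{-1}\Vert\le e^{\sup\Vert\nabla X\Vert}
\qquad\mbox{and}\qquad
\Vert\partial_aT_s\Vert\le e^{\sup\Vert\nabla X\Vert}\,\sup\Vert\partial_aX\Vert .
\end{equation}
These bounds do not involve the dimension. We shall use them on the configuration space of $N$ particles.

The state space $(E,\eta)$ of one particle is of one of two kinds:
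\begin{itemize}
\item a closed connected Riemannian manifold with its normalized volume, and then $L=\Delta$;
\item the space $\RR^d$ with $\eta=\gamma_d$, and then $L=\Delta-x\cdot\nabla$.
\end{itemize}
Divergences are taken relative to $\eta$ or to $\eta^N:=\eta^{\otimes N}$, so that $L=\dv\nabla$.

Let $H$ be a separable Hilbert space. Let $\Lambda:E\to H$ be a smooth bounded map with bounded derivatives of all orders, and set $\rho:=\sup\Vert\Lambda\Vert$. Let $F:H\to\RR$ be a smooth function, each derivative of which is bounded on bounded sets. \emph{These are the only standing assumptions.} The Gibbs measure on $E^N$ is
\begin{equation}\label{gibbs}
\pi_N(dx)\propto e^{-NF(m(x))}\,\eta^N(dx)\qquad\mbox{with}\qquad m(x):=\frac1N\sum_{i=1}^N\Lambda(x_i).
\end{equation}
The inverse temperature is included in $F$. The interacting diffusion is the $\pi_N$-reversible process with generator
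\begin{equation}\label{gen}
L_N=\sum_{i=1}^N\Big(L_{x_i}-\big\langle\nabla F(m(x)),\nabla\Lambda(x_i)\big\rangle\cdot\nabla_{x_i}\Big).
\end{equation}

Its McKean--Vlasov limit is the gradient flow of the free energy
$$
\Phi(\mu):=F(\mu(\Lambda))+\Ent(\mu\,|\,\eta).
$$
For $p\in H$, let $\eta_p$ be the probability measure proportional to $e^{-\langle p,\Lambda\rangle}\eta$. The stationary laws of the nonlinear diffusion are the solutions of $\mu=\eta_{\nabla F(\mu(\Lambda))}$, and we call them \emph{equilibria}. The \emph{index} and the \emph{nullity} of an equilibrium are those of the second variation of $\Phi$, which is the form
\begin{equation}\label{second}
g\mapsto\mu(g^2)+\nabla^2F(\mu(\Lambda))\big(\mu(g\Lambda),\mu(g\Lambda)\big)
\end{equation}
on the space $L^2_0(\mu)$ of centered square integrable functions.

\subsection{Statement of the main results and organisation of the article}

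The example to keep in mind is the Langevin system with pair energy
\begin{equation}\label{pair}
F(\mu(\Lambda))=\int U\,d\mu+\frac12\iint W\,d\mu\,d\mu .
\end{equation}
On a closed manifold, every smooth $U$ and every smooth symmetric $W$ can be written in this way. On $\RR^d$ one may take any $U\in C_b^\infty$ and $W(x,x')=W_0(x-x')$, with $W_0$ an even Schwartz function. Both facts are checked in the appendix. Smooth many-body energies are also covered by (\ref{gibbs}).

Arnaudon and Del Moral \cite{AD} studied the stability of interacting diffusions through their first variational equation. Under a negative upper bound on the logarithmic norm of the linearized drift, they obtained exponential contraction at a rate independent of $N$. The contraction holds almost surely when the noise is additive. Such conditions force a unique equilibrium, and so does the convexity used by Malrieu \cite{Mal}.

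Logarithmic Sobolev inequalities uniform in $N$ have since been proved for weak interactions \cite{GLWZ}, for flat convex energies \cite{CNZ,Wang}, and under a gradient inequality for a projected free energy \cite{BBD}. Delgadino, Gvalani, Pavliotis and Smith \cite{DGPS} related their failure to phase transitions. At and beyond a transition, the relaxation time has been found in particular models. It is of order $\sqrt N$ at the critical point of \cite{Daw} and of order $N$ for synchronized rotators \cite{BGP}. The spectral gap of the $O(n)$ model is treated in \cite{BM}.

In each of these examples the system behaves like independent particles together with a few slow collective variables. Our main result makes this description exact, for every model and on the whole configuration space.

\begin{theo}[Splitting]\label{main}
There are an integer $k\ge1$, a constant $C$ and a smooth function $S$ on $\RR^k$, equal to $|\varphi|^2/2$ plus a constant outside a ball, with the following properties.
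\begin{enumerate}
\item For every $N\ge1$ there is a diffeomorphism $\Psi_N$ of $\RR^k\times E^N$, commuting with permutations of the particles, such that
\begin{equation}\label{split}
(\Psi_N)_\#\big(\nu_N\otimes\eta^N\big)=\gamma_k\otimes\pi_N
\qquad\mbox{and}\qquad
\Vert D\Psi_N\Vert\vee\Vert D\Psi_N^{-1}\Vert\le C .
\end{equation}
Here $\nu_N$ is a probability measure on $\RR^k$ of the form
$$
\nu_N(dy)\propto\varrho_N(y)\,e^{-NS(y/\sqrt N)}\,dy,\qquad C^{-1}\le\varrho_N\le C,\qquad|\nabla\varrho_N|\le C/\sqrt N .
$$
\item The critical points of $S$ are in bijection with the equilibria. The bijection preserves index and nullity, and the critical value of $S$ is the free energy of the equilibrium.
\end{enumerate}
The numbers $k$ and $C$ are bounded in terms of $E$ and of bounds for finitely many derivatives of $\Lambda$ and $F$. In particular they are uniform over bounded ranges of the inverse temperature.
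\end{theo}

The density of $\pi_N$ relative to $\eta^N$ varies by factors exponential in $N$, so perturbative transport estimates do not yield (\ref{split}). The factor $\gamma_k$ on the right only equalizes the dimensions. Everything that deteriorates with $N$ is carried by the single factor $\nu_N$. For instance, the isoperimetric profiles of the two measures in (\ref{split}) agree up to the factor $C$.

Section~\ref{sec-diff} gives the dynamical consequences. Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of $-L_N$. Truncated at $1$, they are comparable to the eigenvalues of a diffusion on $\RR^k$, uniformly in $N$ and in their rank. The same holds for the logarithmic Sobolev constant (theorem~\ref{transfer}). Suppose for example that the equilibria other than the minimizers have positive index. Then for all $j,N\ge1$ we obtain (theorem~\ref{slow})
$$
\lambda_j\wedge1\asymp
\begin{cases}
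(j^{3/2}/\sqrt N)\wedge1&\mbox{at a quartic critical point of nullity one,}\\
(j^{2/n}/N)\wedge1&\mbox{for a connected nondegenerate $n$-manifold of minimizers.}
\end{cases}
$$
These laws also show that $\nu_N$ cannot in general be replaced by a Gaussian measure. It can when the equilibrium is unique and nondegenerate. On $\RR^d$, almost sure contraction in the sense of \cite{AD} then holds without convexity, after a bounded change of metric (corollary~\ref{as}).

The ingredients of the proof have precedents.
\begin{itemize}
\item Linearizing the concave modes with a Gaussian variable is the Hubbard--Stratonovich transformation. It is used for functional inequalities in \cite{BB,BBD}, and \cite{BBD} is the closest earlier reduction to a projected free energy.
\item Transport by a flow is Moser's method \cite{DM,Mos}. Solving the transport equation only to leading order in $N$, with a mean field vector field, is an idea of Bekerman, Figalli and Guionnet \cite{BFG} for $\beta$-ensembles.
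\item Dimension-free Lipschitz maps go back to Caffarelli \cite{Caf}, and their heat flow construction to \cite{KM}; see also \cite{FMS}. Chewi, Nitanda and Zhang \cite{CNZ} constructed such a map from the Gaussian measure for flat convex mean field energies.
\end{itemize}
Approximate decompositions of low complexity Gibbs measures into mixtures of products are given in \cite{Aus,Eld}. To our knowledge, no exact two-sided equivalence valid through phase transitions was known.

The method needs smooth bounded interactions of gradient type. Singular, unbounded and non-gradient interactions are not treated, and the constants are not sharp.

Section~\ref{sec-free} defines $S$ and proves the second part of theorem~\ref{main}. Section~\ref{sec-flow} constructs $\Psi_N$. Some technical estimates are proved in the appendix.

\section{Nonlinear free energies}\label{sec-free}

\subsection{Some covariance estimates}

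Replacing $(\Lambda,F)$ by $(b\Lambda,F(\cdot/b))$ changes neither $\pi_N$ nor $\Phi$. Taking $b$ large, we may assume that
$$
\nabla^2F\ge-I\quad\mbox{on the ball}\quad\BB:=\{m\in H:\Vert m\Vert<\rho+1\}.
$$
We set $R:=4(\rho+1)$ and $p_0:=\sup_\BB\Vert\nabla F\Vert+\rho+R+3$.

Let $G(p):=\eta_p(\Lambda)$, and let $K(p)$ be the covariance operator of $\Lambda$ under $\eta_p$. Then $DG=-K$, and $G$ has bounded derivatives of all orders on bounded sets. When $\Vert p\Vert\le p_0$, the density of $\eta_p$ is at most $e^{2\rho p_0}$. Hence
$$
K(p)\le e^{2\rho p_0}M\qquad\mbox{with}\qquad M:=\eta(\Lambda\otimes\Lambda),\qquad\operatorname{Tr}M\le\rho^2 .
$$
Let $\Pi$ be the orthogonal projection onto the eigenspaces of $M$ with eigenvalues larger than $e^{-2\rho p_0}/2$. If there are none, take any projection of rank one. The rank $k$ of $\Pi$ is at most $1+2\rho^2e^{2\rho p_0}$, and we identify $\Pi H$ with $\RR^k$. By construction,
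\begin{equation}\label{cov}
\Vert(I-\Pi)K(p)(I-\Pi)\Vert\le1/2\qquad\mbox{whenever}\quad\Vert p\Vert\le p_0 .
\end{equation}

For $a\in\RR^k$ with $|a|<R+2$ and for $s\in[0,1]$, define
$$
V_a(m):=F(m)+\tfrac12\Vert\Pi m\Vert^2-\langle a,m\rangle\qquad\mbox{and}\qquad Z(m):=m-G(s\nabla V_a(m)).
$$
On $\BB$ we have $\Vert\nabla V_a\Vert\le p_0$ and $\nabla^2V_a\ge-(I-\Pi)$.

Take $m,m'\in\BB$ and put $p=s\nabla V_a(m)$ and $p'=s\nabla V_a(m')$. We integrate first along the segment from $p'$ to $p$, and then along the segment from $m'$ to $m$. This gives
\begin{equation}\label{secant}
Z(m)-Z(m')=B(m,m')\,(m-m')\qquad\mbox{with}\qquad B(m,m'):=I+\overline K\,\overline H,
\end{equation}
where
$$
\overline K:=\int_0^1K(p'+t(p-p'))\,dt\qquad\mbox{and}\qquad\overline H:=s\int_0^1\nabla^2V_a(m'+t(m-m'))\,dt .
$$
The average $\overline K$ also satisfies (\ref{cov}). Therefore
$$
I+\overline K^{1/2}\,\overline H\,\overline K^{1/2}\ge I-\overline K^{1/2}(I-\Pi)\overline K^{1/2}\ge I/2 .
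$$
It follows that $B$ is invertible, with
\begin{equation}\label{inv}
B^{-1}=I-\overline K^{1/2}\big(I+\overline K^{1/2}\,\overline H\,\overline K^{1/2}\big)^{-1}\overline K^{1/2}\,\overline H
\qquad\mbox{and}\qquad\Vert B^{-1}\Vert\le C .
\end{equation}
The operator $B$ is smooth in $(s,a,m,m')$ with bounded derivatives. By (\ref{inv}), so is $B^{-1}$.

\begin{lem}\label{fixed}
The map $Z$ has exactly one zero $m_*=m_*(s,a)$ in $\BB$. It is a smooth function of $(s,a)$ with bounded derivatives. The function
$$
\Gamma_s(a):=\inf_\mu\big\{sV_a(\mu(\Lambda))+\Ent(\mu\,|\,\eta)\big\}
$$
satisfies $\Gamma_0=0$, $\partial_s\Gamma_s(a)=V_a(m_*)$ and $\nabla\Gamma_s(a)=-s\,\Pi m_*$. The infimum is attained at $\mu=\eta_{s\nabla V_a(m_*)}$.
\end{lem}

\begin{proof}
The entropy has weakly compact sublevel sets. The map $\mu\mapsto\mu(\Lambda)$ is continuous from the weak topology to the norm of $H$. Hence a minimizer $\mu$ exists.

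Set $p=s\nabla V_a(\mu(\Lambda))$. Compare $\mu$ with $(1-t)\mu+t\mu'$, use the convexity of the entropy, and let $t\to0$. This shows that $\mu$ minimizes $\mu'\mapsto\langle p,\mu'(\Lambda)\rangle+\Ent(\mu'|\eta)$. Thus $\mu=\eta_p$ and $Z(\mu(\Lambda))=0$.

Uniqueness follows from (\ref{secant}). Since $DZ(m)=B(m,m)$, the implicit function theorem and (\ref{inv}) give the regularity of $m_*$. Finally, $\Gamma$ is an infimum of affine functions of $s$, and also of $a$. The stated derivatives are supergradients, and they are continuous.
\end{proof}

\subsection{A reduced free energy}

Fix a smooth compactly supported function $\theta$ on $[0,\infty[$ with $\theta(r)=r$ on $[0,R]$, $0\le\theta\le R+1$ and $|\theta'|\le1$. Put $\chi(\varphi):=\theta(|\varphi|)\varphi/|\varphi|$ on $\RR^k$. Then $D\chi$ is symmetric, $\Vert D\chi\Vert\le1$ and $|\chi(\varphi)|\le|\varphi|$. We define
$$
Q(\varphi,z):=\tfrac12|\varphi|^2-\langle\chi(\varphi),z\rangle+\tfrac12|z|^2 .
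$$
This is $|\varphi-z|^2/2$ when $|\varphi|\le R$. The truncation $\chi$ keeps all the tilts of $\eta$ bounded. We have
\begin{equation}\label{QV}
Q(\varphi,\Pi m)+F(m)=\tfrac12|\varphi|^2+V_{\chi(\varphi)}(m).
\end{equation}
The reduced free energy is
\begin{equation}\label{defS}
S(\varphi):=\inf_\mu\big\{\Phi(\mu)+Q(\varphi,\Pi\mu(\Lambda))\big\}=\tfrac12|\varphi|^2+\Gamma_1(\chi(\varphi)).
\end{equation}
It is smooth, and it equals $|\varphi|^2/2+\Gamma_1(0)$ outside the support of $\chi$.

\begin{prop}\label{dict}
The map $\mu\mapsto\Pi\mu(\Lambda)$ is a bijection from the equilibria onto the critical points of $S$. It preserves value, index and nullity.
\end{prop}

\begin{proof}
Write $m_*(a)$ for $m_*(1,a)$. By lemma~\ref{fixed},
$$
\nabla S(\varphi)=\varphi-D\chi(\varphi)\,\Pi m_*(\chi(\varphi)).
$$
At a critical point $|\varphi|\le\rho$, so $\chi$ is the identity nearby and $\varphi=\Pi m_*(\varphi)$. Then $\nabla V_\varphi(m_*)=\nabla F(m_*)$. Hence the minimizer $\mu$ in (\ref{defS}) is an equilibrium, and $S(\varphi)=\Phi(\mu)$.

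Conversely, let $\mu$ be an equilibrium and put $\varphi=\Pi\mu(\Lambda)$. Then $\mu(\Lambda)$ is a zero of $Z$ for $(s,a)=(1,\varphi)$. So it equals $m_*(\varphi)$, and $\varphi$ is critical.

At such a point, define $A:L^2_0(\mu)\to H$ by $Ag=\mu(g\Lambda)$. Then $AA^*$ is the covariance of $\Lambda$ under $\mu$. By (\ref{cov}),
$$
J:=I+A^*(\nabla^2F+\Pi)A\ge I/2 .
$$
Differentiating $Z(m_*)=0$ in $a$ gives $Dm_*=AJ^{-1}A^*\Pi$. With $Y:=\Pi AJ^{-1/2}$ we obtain $\nabla^2S=I-YY^*$. The form (\ref{second}) is represented by
$$
J-A^*\Pi A=J^{1/2}(I-Y^*Y)J^{1/2}.
$$
The operators $YY^*$ and $Y^*Y$ have the same nonzero eigenvalues, with the same multiplicities. So the indices and the nullities agree.
\end{proof}

\section{Interacting flows}\label{sec-flow}

\subsection{A first order differential calculus}

In this section we transport $\eta^N$ to the measure $e^{-NV_a(m)}\eta^N$, up to a bounded density. We follow the path of measures $e^{-sNV_a(m)}\eta^N$.

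The first step is to divide the energy by $Z$. With $m_*=m_*(s,a)$, set
$$
q(m):=\big(B(m,m_*)^{-1}\big)^*\int_0^1\nabla V_a(m_*+t(m-m_*))\,dt .
$$
By (\ref{secant}), for \emph{every} $m\in\BB$ we have
\begin{equation}\label{division}
V_a(m)-V_a(m_*)=\langle q(m),\,m-G(p)\rangle\qquad\mbox{with}\quad p=p(m):=s\nabla V_a(m).
\end{equation}

The second step is a one-particle divergence equation. For every $j\ge1$, the operator $\nabla L^{-1}$ maps centered functions in $C_b^j(E)$ boundedly to $C_b^j$ vector fields. On a closed manifold this follows from the Schauder estimates. On $\RR^d$, Mehler's formula gives
$$
\Vert\nabla^{j+1}e^{tL}f\Vert_\infty\le Ce^{-t}(1-e^{-2t})^{-1/2}\Vert\nabla^jf\Vert_\infty\qquad(j\ge0),
$$
which is integrable in $t$. We may therefore define a vector field on $E$ by
$$
w(m,\cdot):=e^{\langle p,\Lambda\rangle}\;\nabla L^{-1}\Big[e^{-\langle p,\Lambda\rangle}\,\langle q(m),\Lambda-G(p)\rangle\Big].
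$$
The function in brackets is centered, by the definition of $G$. We get
\begin{equation}\label{one}
\dv w-w\cdot\nabla\langle p,\Lambda\rangle=\langle q(m),\Lambda-G(p)\rangle .
\end{equation}
Each $C_b^j(E)$ is a Banach algebra, and $p\mapsto\langle p,\Lambda\rangle$ is a bounded linear map into it. Hence $w$ is smooth in $(s,a,m)$ and in the point of $E$, with bounded derivatives of all orders.

Now consider the mean field vector field on $E^N$
$$
X_s(x):=\big(w(m(x),x_i)\big)_{1\le i\le N},
$$
and let $T_s$ be its flow. Summing (\ref{one}) over the particles and using (\ref{division}), we find
\begin{equation}\label{key}
\dv X_s-sN\,X_s\cdot\nabla(V_a\circ m)=N\big(V_a(m)-V_a(m_*)\big)+r_s .
\end{equation}
The remainder comes from differentiating $w$ through $m(x)$:
$$
r_s(x):=\frac1N\sum_{i=1}^N\operatorname{Tr}\big[D_mw(m(x),x_i)\,D\Lambda(x_i)\big].
$$

The Cauchy--Schwarz inequality gives $\Vert Dm\Vert\le C/\sqrt N$. For a tangent vector $u=(u_i)$, the $i$-th component of $\nabla_uX_s$ is $\nabla_{u_i}w+D_mw\,(Dm\,u)$. Its length is at most $C|u_i|+C|u|/\sqrt N$. Likewise, the derivative of $r_s$ in each $x_i$ is $O(1/N)$. Consequently,
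\begin{equation}\label{bounds}
\Vert\nabla X_s\Vert\le C,\qquad\Vert\partial_aX_s\Vert\le C\sqrt N,\qquad|r_s|+|\partial_ar_s|+\sqrt N\,|\nabla r_s|\le C .
\end{equation}

Let $e^{\ell_s}\eta^N$ be the pullback of $e^{-sNV_a(m)}\eta^N$ by $T_s$. The logarithm of the Jacobian of $T_s$ has derivative $(\dv X_s)\circ T_s$. By (\ref{key}) and lemma~\ref{fixed},
$$
\partial_s\ell_s=\Big[-NV_a(m)-sN\,X_s\cdot\nabla(V_a\circ m)+\dv X_s\Big]\circ T_s=-N\,\partial_s\Gamma_s(a)+r_s\circ T_s .
$$
Thus all the terms of order $N$ that depend on $x$ have cancelled. Write $T^a:=T_1$ and $h_a:=\int_0^1r_s\circ T_s\,ds$. Combining (\ref{var}) and (\ref{bounds}) proves the following proposition.

\begin{prop}\label{flow}
The diffeomorphism $T^a$ of $E^N$ pulls $e^{-NV_a(m)}\eta^N$ back to $e^{-N\Gamma_1(a)+h_a}\eta^N$. Moreover,
$$
\Vert DT^a\Vert+\Vert(DT^a)^{-1}\Vert+N^{-1/2}\Vert\partial_aT^a\Vert+|h_a|+|\partial_ah_a|+\sqrt N\,|\nabla h_a|\le C .
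$$
\end{prop}

\subsection{Some gradient estimates on product spaces}

We next remove a bounded density exactly. Let $P_t$ be the semigroup of $N$ independent particles with generator $L$. In the appendix we show that
\begin{equation}\label{heat}
|\nabla P_tf|\le C\,\frac{e^{-ct}}{\sqrt t}\,\Vert f\Vert_\infty
\qquad\mbox{and}\qquad
\Vert\nabla^2P_tf\Vert\le C\,\frac{e^{-ct}}{\sqrt t}\,\big(\Vert f\Vert_\infty+\Vert\nabla f\Vert_\infty\big),
\end{equation}
with constants that depend only on $E$.

\begin{prop}\label{moser}
Let $f$ be a function on $\RR^k\times E^N$ with bounded derivatives of all orders. Suppose that, for some $\kappa\geq 1$,
$$
\eta^N(f(y,\cdot))=1,\qquad\kappa^{-1}\le f\le\kappa,\qquad|\nabla_{(y,x)}f|\le\kappa .
$$
Then there is a diffeomorphism $(y,x)\mapsto(y,\widetilde T^y(x))$ such that $\widetilde T^y$ pushes $\eta^N$ to $f(y,\cdot)\eta^N$. Its derivative and its inverse derivative are bounded in terms of $\kappa$ and $E$ only.
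\end{prop}

\begin{proof}
Set $Y:=\int_0^\infty\nabla_xP_tf(y,\cdot)\,dt$. This is a smooth vector field with $\dv Y=1-f$. Apply (\ref{heat}) to $f$, and its first inequality to the directional derivatives of $f$ in $y$. We obtain
$$
|Y|+\Vert\nabla_xY\Vert+\Vert\partial_yY\Vert\le C\kappa .
$$
Let $f_s:=1+s(f-1)\ge\kappa^{-1}$ and $v_s:=Y/f_s$. Then $\partial_sf_s+\dv(f_sv_s)=0$, so the flow of $v_s$ carries $\eta^N$ to $f\eta^N$ at time $1$. The first derivatives of $v_s$ in $(y,x)$ are bounded in terms of $\kappa$ and $E$. We conclude with (\ref{var}).
\end{proof}

\subsection{Proof of the splitting theorem}

For $z\in\RR^k$ with $|z|<R/4$, define
$$
\Theta_z(\varphi):=\frac{\sqrt{2Q(\varphi,z)}}{|\varphi-z|}\,(\varphi-z).
$$
This map is $\varphi-z$ when $|\varphi|\le R$, and it satisfies $|\Theta_z(\varphi)|^2/2=Q(\varphi,z)$. We check in the appendix that $\Theta_z$ is a diffeomorphism of $\RR^k$ and that
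\begin{equation}\label{shear}
\mathcal J(\varphi,z):=\det D\Theta_z(\varphi)\ge c,\qquad\Vert D^j_{(\varphi,z)}\Theta\Vert\le C_j\quad\mbox{for all }j\ge1 .
\end{equation}
Write $\varphi=y/\sqrt N$, and consider the two maps
$$
\Psi^{(1)}(y,x):=\big(\sqrt N\,\Theta_{\Pi m(x)}(\varphi),\,x\big)
\qquad\mbox{and}\qquad
\Psi^{(2)}(y,x):=\big(y,\,T^{\chi(\varphi)}(x)\big).
$$
Both have block triangular derivatives, and the diagonal blocks are bounded with bounded inverses. The off-diagonal block of $D\Psi^{(1)}$ is bounded because $\sqrt N\Vert Dm\Vert\le C$. That of $D\Psi^{(2)}$ is bounded because $N^{-1/2}\Vert\partial_aT^a\Vert\le C$. So both maps are diffeomorphisms that are bi-Lipschitz uniformly in $N$.

By (\ref{QV}), the pullback of $\gamma_k\otimes\pi_N$ by $\Psi^{(1)}$ is proportional to
$$
e^{-N|\varphi|^2/2}\;e^{-NV_{\chi(\varphi)}(m(x))}\;\mathcal J(\varphi,\Pi m(x))\;dy\,\eta^N(dx).
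$$
We pull this measure back by $\Psi^{(2)}$. By proposition~\ref{flow} and (\ref{defS}), the result is proportional to
$$
e^{-NS(\varphi)}\,\varrho(y,x)\,dy\,\eta^N(dx)\qquad\mbox{with}\qquad
\varrho(y,x):=e^{h_{\chi(\varphi)}(x)}\,\mathcal J\big(\varphi,\Pi m(T^{\chi(\varphi)}x)\big).
$$
The estimates above give $c\le\varrho\le C$ and $|\nabla_{(y,x)}\varrho|\le C/\sqrt N$. For fixed $N$, all the derivatives of $\varrho$ are bounded.

Set $\varrho_N(y):=\eta^N(\varrho(y,\cdot))$. Let $\Psi^{(3)}$ be the map given by proposition~\ref{moser} for $f=\varrho/\varrho_N$. Then
$$
\Psi_N:=\Psi^{(1)}\circ\Psi^{(2)}\circ\Psi^{(3)}
$$
satisfies (\ref{split}). Each of the three constructions commutes with permutations of the particles. Each constant depends only on the quantities listed in the theorem. Together with proposition~\ref{dict}, this proves theorem~\ref{main}.\qed

\subsection{Some extensions}

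The particles need not be exchangeable. Let $m(x)=N^{-1}\sum_i\Lambda_i(x_i)$, where the maps $\Lambda_i$ and their derivatives are bounded uniformly in $i$. Make the following changes:
\begin{itemize}
\item define $\eta_{i,p}$, $G_i$, $K_i$ and $M_i$ from $\Lambda_i$, and let $G$, $K$ and $M$ be their averages over $i$;
\item replace $\mu$ by an $N$-tuple $(\mu_i)$, and replace $\mu(\Lambda)$ and the entropy by their averages over $i$;
\item define the field $w_i$ of the $i$-th particle with $(\Lambda_i,G_i)$ in place of $(\Lambda,G)$.
\end{itemize}
The trace of $M$ is still at most $\rho^2$. Summing (\ref{one}) still gives $N\langle q,m-G(p)\rangle$. So the proof of (\ref{split}) goes through with the same bounds on $k$ and $C$, although $S$ now depends on the family $(\Lambda_i)$. This covers bounded quenched fields, and couplings $\langle u_i,v_j\rangle W(x_i,x_j)/N$ with bounded Hilbert space vectors $u_i,v_j$.

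\section{Mean field interacting diffusions}\label{sec-diff}

\subsection{Stability properties}

For a probability measure $\mu$ on a Riemannian manifold, let $\lambda_0(\mu)\le\lambda_1(\mu)\le\dots$ be the min-max values of $\mu(|\nabla f|^2)/\mu(f^2)$. Let $\alpha(\mu)$ be the largest constant such that $\alpha\Ent_\mu(f^2)\le2\mu(|\nabla f|^2)$. The numbers $\lambda_j(\pi_N)$ are the eigenvalues of $-L_N$. The law of the process (\ref{gen}) converges to $\pi_N$ in relative entropy at the rate $2\alpha(\pi_N)$.

We compare these quantities with those of the explicit measure
$$
\overline\nu_N(dy)\propto e^{-NS(y/\sqrt N)}\,dy\qquad\mbox{on }\RR^k .
$$

\begin{theo}\label{transfer}
Uniformly in $N\ge1$ and $j\ge0$, we have $\lambda_j(\gamma_k\otimes\pi_N)\asymp\lambda_j(\overline\nu_N\otimes\eta^N)$. In addition,
$$
\lambda_j(\pi_N)\wedge1\asymp\lambda_j(\overline\nu_N)\wedge1
\qquad\mbox{and}\qquad
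\alpha(\pi_N)\wedge1\asymp\alpha(\overline\nu_N)\wedge1 .
$$
\end{theo}

\begin{proof}
Composition with $\Psi_N$ preserves $L^2$ norms and entropies, and it changes Dirichlet forms by a factor at most $C^2$. The density $\varrho_N$ changes each Rayleigh quotient by a bounded factor. It also changes $\alpha$ by a bounded factor, by the Holley--Stroock lemma \cite{BGL}. This proves the first assertion and its analogue for $\alpha$.

Suppose that $\mu'$ has spectral gap $g$. Split $L^2(\mu\otimes\mu')$ into the functions of the first variable and their orthogonal complement. This gives $\lambda_j(\mu\otimes\mu')\wedge g=\lambda_j(\mu)\wedge g$. Tensorization gives $\alpha(\mu\otimes\mu')=\alpha(\mu)\wedge\alpha(\mu')$. It remains to note that $\gamma_k$ has gap and logarithmic Sobolev constant $1$, while those of $\eta^N$ are positive and independent of $N$.
\end{proof}

No assumption is made on the equilibria. Every finite dimensional low temperature estimate, such as those of \cite{MS}, therefore passes to the particle system up to constants whenever $S$ meets its hypotheses.

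\subsection{Slow modes at phase transitions}

Let $\Sigma$ be the compact set of critical points of $S$ with index zero. By proposition~\ref{dict}, it represents the equilibria with no direction of negative second variation. The other equilibria may be arbitrarily degenerate.

A minimum of nullity one has \emph{order $2\ell$} if $S=\min S+t^{2\ell}+|v|^2/2$ in some chart $(t,v)\in\RR\times\RR^{k-1}$. For the pair energy (\ref{pair}), $S$ is real analytic near its critical points. By the splitting lemma of \cite{GM}, every isolated minimum of nullity one then has a finite order.

\begin{theo}\label{slow}
The following estimates hold uniformly in $N\ge1$ and $j\ge1$.
\begin{enumerate}
\item {\rm(Critical point.)} If $\Sigma$ is one point, of nullity one and order $2\ell$, then
$$
\lambda_j(\pi_N)\wedge1\asymp\big(N^{-(1-1/\ell)}\,j^{\,2-1/\ell}\big)\wedge1 .
$$
\item {\rm(Continuous symmetry breaking.)} If $\Sigma$ is a connected submanifold of dimension $n\ge1$ on which the nullity equals $n$, then
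$$
\lambda_j(\pi_N)\wedge1\asymp\big(j^{2/n}/N\big)\wedge1 .
$$
\item {\rm(Metastability.)} If $\Sigma$ consists of $n$ points of nullity zero, then
$$
\lambda_{n-1}(\pi_N)\le Ce^{-cN}\qquad\mbox{and}\qquad\lambda_n(\pi_N)\ge c .
$$
\end{enumerate}
\end{theo}

\begin{proof}
By theorem~\ref{transfer} it suffices to treat $\overline\nu_N$. Its spectral gap is positive for each $N$, so we may take $N$ large. In the variable $\varphi=y/\sqrt N$, put
$$
d\omega:=e^{-NS}d\varphi,\qquad\Vert f\Vert^2:=\int f^2d\omega,\qquad\Ea(f):=\frac1N\int|\nabla f|^2d\omega .
$$
We prove in the appendix that, for every fixed neighborhood $O$ of $\Sigma$ and all large $N$,
\begin{equation}\label{loc}
\Vert f\Vert^2\le C\int_Of^2\,d\omega+C\,\Ea(f).
\end{equation}

We use two consequences of the min-max principle. First, suppose that $O$ is covered with bounded overlap by at most $j$ cells. Suppose that each cell satisfies a Poincar\'e inequality with constant $\vartheta$, for the restrictions of $\omega$ and $\Ea$. Applying (\ref{loc}) to functions with mean zero on every cell gives $\lambda_j\ge c/(1+\vartheta)$. Second, $j+1$ functions with disjoint supports and $\Ea(f)\le\epsilon\Vert f\Vert^2$ give $\lambda_j\le\epsilon$.

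By the definition of the order and by the Morse--Bott lemma, $\Sigma$ is covered by finitely many charts of bounded distortion in which
$$
S=\mbox{constant}+g(t)+|v|^2/2,\qquad|v|<\delta .
$$
In case 1, $g(t)=t^{2\ell}$. In case 2, $t\in\RR^n$ and $g=0$. In case 3 there is no variable $t$.

Our cells have the form $D\times\{|v|<\delta\}$. The weight $e^{-N|v|^2/2}$ on a ball has Poincar\'e constant at most $1/N$. Let $\vartheta'$ be the usual Poincar\'e constant of $e^{-Ng}$ on $D$. By tensorization, $\vartheta\le C(1+N\vartheta')$.

\emph{Case 3.} The $n$ charts serve as cells, so $\lambda_n\ge c$. Cutoff functions equal to $1$ near the $n$ minima give $\lambda_{n-1}\le Ce^{-cN}$.

\emph{Case 2.} For $j$ above a fixed threshold, take for $D$ at most $j$ cubes of side $r\asymp j^{-1/n}$. Then $\vartheta'\le Cr^2$, which gives the lower bound. For smaller $j$, take the union of the charts as a single cell. Two charts that meet on $\Sigma$ share a fixed fraction of their mass, and $\Sigma$ is connected. Chaining their Poincar\'e inequalities gives $\vartheta\le CN$.

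For the upper bound, take bump functions of $t$ on $j+1$ disjoint cubes of side $r\asymp j^{-1/n}$. Multiply them by a fixed cutoff in $v$. Their Rayleigh quotients are at most $C/(Nr^2)$.

\emph{Case 1.} Put $\tau:=N^{-1/(2\ell)}$. For $b\ge1$, put $r:=\tau\,b^{1-2\ell}$. Divide $\{|t|\le b\tau\}$ into $O(b^{2\ell})$ intervals of length at most $r$, and intersect them with the chart. On each of them $Ng$ varies by at most $C$, so $\vartheta'\le Cr^2$.

On the two remaining intervals the weight decreases outwards, with logarithmic slope at least $1/r$. Integration by parts gives Hardy's inequality there, and hence $\vartheta'\le4r^2$. Choosing $b^{2\ell}\asymp j$, we get
$$
Nr^2\asymp N^{1-1/\ell}\,j^{-(2-1/\ell)} .
$$
This is the lower bound for $j$ above a fixed threshold. For smaller $j$, use the whole chart as one cell. Hardy's inequality for the weight $e^{-u^{2\ell}}$, with $u=t/\tau$, gives $\vartheta'\le C\tau^2$.

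For the upper bound take $b^{2\ell}=j+1$. Place bumps on $j+1$ disjoint intervals of length $r$ in $[0,b\tau]$, and multiply them by a cutoff in $v$. This is possible as long as $j\le cN$. For larger $j$ the claimed upper bound is trivial.
\end{proof}

\subsection{Some almost sure estimates}

We finish with the regime that corresponds to the contraction estimates of \cite{AD}.

\begin{cor}\label{as}
Suppose that there is exactly one equilibrium and that its nullity is zero. Then (\ref{split}) holds with $\gamma_k$ in place of $\nu_N$.

If moreover $E=\RR^d$, there is a diffusion $\xi_t(z)$ on $\RR^{k+dN}$ that is reversible for $\gamma_k\otimes\pi_N$, has diffusion matrix between $cI$ and $CI$, and satisfies almost surely
$$
|\xi_t(z)-\xi_t(z')|\le C\,e^{-t}\,|z-z'|\qquad\mbox{for all }t\ge0\mbox{ and all }z,z'.
$$
\end{cor}

\begin{proof}
The only critical point $\varphi_*$ of $S$ is a nondegenerate minimum. Let $\Xi_0$ be a Morse chart, so that $S(\Xi_0(u))=\min S+|u|^2/2$. A partition of unity gives a vector field $X$ on $\RR^k\setminus\{\varphi_*\}$ with $X\cdot\nabla S=1$. We can take it equal to the image of $u/|u|^2$ near $\varphi_*$, and to $\varphi/|\varphi|^2$ outside a ball.

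Fix a small $r_0>0$. For a unit vector $e$, let $\Xi(re)$ be the point reached from $\Xi_0(r_0e)$ along the flow of $X$ at time $(r^2-r_0^2)/2$. This map agrees with $\Xi_0$ near the origin. Since $S$ is proper, $\Xi$ is a diffeomorphism of $\RR^k$, and $S(\Xi(u))=\min S+|u|^2/2$.

For large $r$ we have $\Xi(re)=\sqrt{r^2+b}\;\sigma(e)$, for a constant $b$ and a diffeomorphism $\sigma$ of the sphere. Hence $(D\Xi)^{-1}$ and all the derivatives of $\Xi$ are bounded.

The pullback of $\nu_N$ by $y\mapsto\sqrt N\,\Xi(y/\sqrt N)$ is therefore $f\gamma_k$, with $f$, $1/f$ and $|\nabla f|$ bounded uniformly in $N$. Apply proposition~\ref{moser} on the Gaussian space $\RR^k$, with no parameter. This proves the first assertion.

For $E=\RR^d$, let $\Psi$ be the resulting map, which pushes $\gamma_{k+dN}$ to $\gamma_k\otimes\pi_N$. Let
$$
O_t(u):=e^{-t}u+\sqrt2\int_0^te^{-(t-s)}dW_s
$$
be the Ornstein--Uhlenbeck flow. Then $\xi_t:=\Psi\circ O_t\circ\Psi^{-1}$ has all the stated properties.
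\end{proof}

The process $\xi_t$ is the Langevin diffusion for a metric that is uniformly equivalent to the Euclidean one. No almost sure contraction is claimed for the process (\ref{gen}) itself.

\section*{Appendix}

\subsection*{Proof of the representation (\ref{pair})}

On a closed manifold, expand $W=\sum w_{\alpha\beta}\,e_\alpha\otimes e_\beta$ in eigenfunctions of the Laplacian. The coefficients decay faster than any power of $\alpha+\beta$, and the $C^j$ norms of $e_\alpha$ grow polynomially. Put $b_\alpha^2:=\sum_\beta|w_{\alpha\beta}|$, and discard the indices with $b_\alpha=0$. The map $\Lambda:=(U,(b_\alpha e_\alpha)_\alpha)$ is smooth with values in $\RR\times\ell^2$. For $m=(u,(m_\alpha))$ take
$$
F(m):=u+\frac12\sum_{\alpha,\beta}w_{\alpha\beta}\,\frac{m_\alpha m_\beta}{b_\alpha b_\beta}.
$$
The quadratic form is bounded, because $2|st|\le s^2+t^2$.

On $\RR^d$, write $W_0(x)=\int\cos(\zeta\cdot x)\,\widehat W(\zeta)\,d\zeta$. Take $\Lambda(x):=(U(x),\cos(\zeta\cdot x),\sin(\zeta\cdot x))$ in $\RR\times L^2(|\widehat W|d\zeta)^2$. The quadratic part of $F$ is given by multiplication by the sign of $\widehat W$.\qed

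\subsection*{Proof of (\ref{heat})}

Let $g_t(x,x')$ be the transition density of one particle relative to $\eta$. For $j=1,2$ we have
\begin{equation}\label{score}
\sup_x\int\big|\nabla^j_xg_t/g_t\big|^2\,g_t\,d\eta(x')\le C\,t^{-j}e^{-ct}.
\end{equation}
On $\RR^d$ this is read off Mehler's formula. On a closed manifold it follows from the spectral gap when $t\ge1$. For $t\le1$ we use the bounds of \cite{Hsu,ST},
$$
|\nabla_x^j\log g_t(x,x')|\le C\big(t^{-1/2}+d(x,x')/t\big)^j,
$$
together with $\int d(x,x')^4g_t\,d\eta(x')\le Ct^2$.

Fix $x\in E^N$ and a tangent vector $u=(u_i)$. Let $x'$ have law $P_t(x,\cdot)$, and set
$$
\alpha_i:=\frac{\nabla_xg_t(x_i,x_i')\cdot u_i}{g_t(x_i,x'_i)}\qquad\mbox{and}\qquad
\beta_i:=\frac{\nabla^2_xg_t(x_i,x_i')(u_i,u_i)}{g_t(x_i,x'_i)} .
$$
These variables are centered, and they are independent for different $i$. Differentiating the product kernel gives
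$$
\nabla_uP_tf=\mathbb E\Big[f(x')\sum_i\alpha_i\Big]\qquad\mbox{and}\qquad
\nabla^2P_tf(u,u)=\mathbb E\Big[f(x')\Big(\sum_{i\ne j}\alpha_i\alpha_j+\sum_i\beta_i\Big)\Big].
$$
By orthogonality and (\ref{score}), the two multipliers of $f(x')$ have $L^2$ norms at most $Ct^{-1/2}e^{-ct}|u|$ and $Ct^{-1}e^{-ct}|u|^2$.

Both multipliers are centered. So the Cauchy--Schwarz inequality bounds the two derivatives by these norms times the standard deviation of $f(x')$. This deviation is at most $\Vert f\Vert_\infty$. For $t\le1$ it is also at most $C\sqrt t\,\Vert\nabla f\Vert_\infty$, by the local Poincar\'e inequality \cite[Section 4.7]{BGL}. The constant in that inequality depends only on a lower curvature bound, which is the same for $E^N$ as for $E$.\qed

\subsection*{Proof of (\ref{shear})}

There is nothing to prove for $|\varphi|\le R$. For $|\varphi|\ge R$ we have $|z|\le|\varphi|/4$. Hence $|\varphi-z|$ and $\sqrt{2Q}$ both lie between $3|\varphi|/4$ and $5|\varphi|/4$. With $e:=(\varphi-z)/|\varphi-z|$,
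$$
\partial_eQ=|\varphi-z|+e\cdot(z-D\chi(\varphi)z)\ge|\varphi-z|-2|z|\ge|\varphi|/4 .
$$
Thus $\partial_e\sqrt{2Q}\ge1/5$. So $\Theta_z$ maps each ray from $z$ increasingly onto the parallel ray from $0$, and
$$
\mathcal J=\big(\sqrt{2Q}/|\varphi-z|\big)^{k-1}\,\partial_e\sqrt{2Q}\ge(3/5)^{k-1}/5 .
$$
For large $|\varphi|$ we have $2Q=|\varphi|^2+|z|^2$, so $\Theta$ is homogeneous of degree one in $(\varphi,z)$. This bounds its derivatives there. Elsewhere they are bounded by compactness.\qed

\subsection*{Proof of (\ref{loc})}

Let $f$ be smooth with compact support, let $e$ be a unit vector, and put $u=fe^{-NS/2}$. Integration by parts gives
\begin{align*}
\int(\partial_ef)^2d\omega&=\int(\partial_eu)^2+\Big(\frac{N^2}4(\partial_eS)^2-\frac N2\,\partial_e^2S\Big)u^2\,d\varphi\\
&=\int\Big(\partial_eu-\frac N2\,u\,\partial_eS\Big)^2-N\,(\partial_e^2S)\,u^2\,d\varphi .
\end{align*}
It follows that
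$$
\Ea(f)\ge\int\Big(\frac N4|\nabla S|^2-\frac12\Delta S\Big)f^2d\omega
\qquad\mbox{and}\qquad
\Ea(f)\ge-\int(\partial_e^2S)\,f^2d\omega .
$$

We may assume that $O$ is open. The critical points outside $O$ form a compact set, and each of them has positive index. Cover them by finitely many balls, on each of which $\partial_e^2S\le-c$ for some fixed $e$. Cover the rest of the complement of $O$ by an open set on which $|\nabla S|\ge c$.

Let $(\psi_i)$ be a subordinate partition of unity on the complement of $O$, with bounded gradients. The Hessian of $S$ is bounded. So for large $N$ the two inequalities above yield
$$
\Vert\psi_if\Vert^2\le C\,\Ea(\psi_if)\le C\,\Ea(f)+\frac CN\,\Vert f\Vert^2 .
$$
Sum over $i$ and absorb the last term.\qed

\end{document}
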